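\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}\newcommand{\A}{\mathbb{A}}\newcommand{\T}{\mathbb{T}}
\newcommand{\Qpbar}{\overline{\mathbb{Q}}_p}
\newcommand{\mc}{\mathcal}\newcommand{\mf}{\mathfrak}
\newcommand{\g}{\mathfrak{g}}\newcommand{\h}{\mathfrak{h}}
\newcommand{\bV}{\mathbf{V}}\newcommand{\bX}{\mathbf{X}}\newcommand{\by}{\mathbf{y}}
\newcommand{\spl}{\mathrm{spl}}\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\Op}{Op}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
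\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\title{Non-vanishing of Gan--Gross--Prasad periods on the components of big Hecke algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $H\subset G$ be a totally definite Gan--Gross--Prasad pair over a totally real field: $\mathrm U(n)\subset\mathrm U(n+1)$, $\mathrm{SO}(n)\subset\mathrm{SO}(n+1)$, or the pair giving triple products of Hilbert modular forms. Let $p$ be a prime at which the groups split. We prove a limit formula, as the level at $p$ grows, for squares of periods averaged against arbitrary bounded coefficients $\alpha(\pi)\beta(\sigma)$. It implies that, when there is no local obstruction, any two positive density families which are principal series at $p$ contain a pair with non-zero period. We deduce, for unitary groups of every rank and for triple products, that every product of irreducible components of the big Hecke algebras contains a classical point with non-zero central $L$-value. This point has the given tame level, and can be taken to have minimal weight (parallel weight $2$ for Hilbert modular forms) or any other weight allowed by the branching law.
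\end{abstract}
\maketitle

\section{Introduction}
\subsection{Central values in $p$-adic families}
Johansson and Newton \cite{JN}, building on \cite{LWX}, showed that if an odd prime $p$ is totally split in a totally real field $F$, then each irreducible component of the eigenvariety of a totally definite quaternion algebra over $F$ has a classical point of parallel weight $2$. Their points are principal series of large conductor at $p$, and by deforming to such points they proved many cases of the parity conjecture. Parity is only the first of the expected constraints on a self-dual family. When the sign is $+1$ one expects, following Greenberg \cite{Gre}, that there is no component on which all the central values vanish.

The difficulty is to isolate one component. Moment formulas such as those of \cite{NV,MRY} average over all components at once. The Burger--Sarnak method \cite{BS,Pra07} produces non-zero periods, but does not control the congruence class of the forms it produces; see also \cite{SO} for a recent equidistribution argument for orthogonal groups. The forms on one component are selected by a $p$-adic condition, and as far as harmonic analysis can tell they are an arbitrary subset of the spectrum.

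In this paper we prove a non-vanishing theorem for arbitrary subsets of positive density, in every rank (Theorem \ref{thmA}). Each component of a big Hecke algebra has positive density, so we obtain a non-zero central value on each product of components (Theorem \ref{thmB}).

The main step is a limit formula (Theorem \ref{formula}). We take the kernel of the projector onto a set of automorphic representations of $G$ and restrict it to $H$. Near the Hecke correspondences the kernel is asymptotically a convolution kernel, by a form of quantum ergodicity. We show that the rest of the kernel has asymptotically no mass along $H$. Both facts come from Mautner's lemma, applied in the dual of the $p$-adic Lie algebra, where principal series correspond to points with non-compact stabiliser. What remains is a positivity property of an infinite product of local integrals. We take the localisation in the dual Lie algebra from the orbit method, as used in \cite{Nel,NV,Mar}. The non-concentration argument is in the spirit of Rudnick and Sarnak \cite{RS}.

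\subsection{Gan--Gross--Prasad periods}\label{ssec:statement}
Let $F$ be a totally real field. We let $H\subset G$ be the restrictions of scalars to $\Q$ of one of the following pairs of $F$-groups.
\begin{itemize}
\item[(U)] $\mathrm U(V')\subset\mathrm U(V)$, where $V=V'\perp Ee$ is a totally positive definite Hermitian space over a CM extension $E/F$, and $\dim V'=n\ge1$.
\item[(O)] $\mathrm{SO}(V')\subset\mathrm{SO}(V)$, where $V=V'\perp Fe$ is a totally positive definite quadratic space, and $\dim V'=n\ge2$.
\item[(T)] $D^\times/F^\times$, embedded diagonally in its square, where $D$ is a totally definite quaternion algebra over $F$.
\end{itemize}
If $w$ is a place of $F$, we write $G_w$ and $H_w$ for the $F_w$-points of these $F$-groups. Let $p$ be a prime such that both $F$-groups are split at every $v\mid p$. We allow $p=2$, and $p$ may decompose in any way in $F$. Choose hyperspecial subgroups $K_p\subset G(\Q_p)$ and $K'_p\subset H(\Q_p)$, and let $K(m)$ and $K'(m)$ be their principal congruence subgroups modulo $p^m$. Fix tame levels $K^p=\prod K_w$ for $G$ and $K'^p=\prod K'_w$ for $H$. Fix weights $\mc L$ and $\mc L'$, that is, irreducible representations of $G(\R)$ and $H(\R)$.

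\begin{definition}
These data are \emph{unobstructed} if $\Hom_{H(\R)}(\mc L,\mc L')\ne0$ and the following holds at each finite $w\nmid p$. For almost every pair of tempered representations $(\pi_w,\sigma_w)$, with respect to Plancherel measure, such that $\pi_w^{K_w}\neq0$ and $\sigma_w^{K'_w}\ne0$, we have $\Hom_{H_w}(\pi_w,\sigma_w)\ne0$.
\end{definition}

This only excludes vanishing for local reasons. It holds at infinity for the trivial weights. It holds at unramified places, and in case (U) it holds for all levels at split places (Lemma \ref{unobs}).

Let $\mc A[\pi]$ be the $\pi$-isotypic space of automorphic forms on $G$. Let $\mc F$ be the set of automorphic representations $\pi$ of $G(\A)$ such that $\pi_\infty\cong\mc L$, $\pi^{K^p}\ne0$, and $\pi_p$ is an irreducible principal series. For $\mc S\subset\mc F$ put
\[d_m(\mc S)=p^{-m\dim G}\sum_{\pi\in\mc S}\dim\mc A[\pi]^{K^pK(m)}.\]
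For large $m$ this is a constant times the proportion of forms of weight $\mc L$ and level $K^pK(m)$ which come from $\mc S$. We define $\mc A'[\sigma]$, $\mc F'$ and $d_m(\mc S')$ for $H$ in the same way. A pair $(\pi,\sigma)$ \emph{has non-zero period} if
\[\int_{H(\Q)\backslash H(\A)}\phi(h)\overline{\phi'(h)}\,dh\ne0\]
for some $\phi\in\mc A[\pi]$ and $\phi'\in\mc A'[\sigma]$.

\begin{theorem}\label{thmA}
Suppose that the data are unobstructed, and let $\varepsilon>0$. There is an integer $m_0$ with the following property. If $m\ge m_0$, and $\mc S\subset\mc F$ and $\mc S'\subset\mc F'$ are any subsets with $d_m(\mc S)\ge\varepsilon$ and $d_m(\mc S')\ge\varepsilon$, then some pair in $\mc S\times\mc S'$ has non-zero period.
\end{theorem}

Fix an isomorphism $\Qpbar\cong\C$. Automorphic representations of a given tame level then define points of the spectrum of the big Hecke algebra of that tame level (see \S\ref{ssec:hecke}). In case (T) we take $K^p=K_1^p\times K_2^p$ and write $K_3^p=K'^p$.

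\begin{theorem}\label{thmB}
Suppose that the data are unobstructed.
\begin{enumerate}
\item In case \textup{(U)}, let $Z$ and $Z'$ be irreducible components of the spectra of the big Hecke algebras of $G$ and $H$. Then there are $\pi\in\mc F$ on $Z$ and $\sigma\in\mc F'$ on $Z'$ such that
\[L(\tfrac12,\mathrm{BC}(\pi)\times\mathrm{BC}(\sigma^\vee))\ne0.\]
\item In case \textup{(T)}, let $Z_i$ be an irreducible component for the tame level $K_i^p$, for $i=1,2,3$. Then there are $\pi_1\boxtimes\pi_2\in\mc F$ and $\pi_3\in\mc F'$, with $\pi_i$ on $Z_i$, such that $L(\frac12,\pi_1\times\pi_2\times\pi_3)\ne0$.
\item In both cases, the same components also contain representations which are unramified at $p$, of some weights, and have non-zero central value.
\end{enumerate}
The components may be replaced by arbitrary non-empty open subsets of the spectra.
\end{theorem}

\begin{remark}
\begin{enumerate}
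\item Theorem \ref{thmB} makes no assumption on residual representations, and no auxiliary primes are added to the level. When $H$ is a torus, much more precise results follow from the methods of Cornut and Vatsal \cite{Cor,Vat}.
\item In case (U), suppose that $F\ne\Q$, that $n\geq2$, that the weights are trivial, and that the residual representations on $Z$ and $Z'$ are absolutely irreducible. The base changes in Theorem \ref{thmB}(1) are then cuspidal. By \cite[Thm.~1.1.5]{LTXZZ}, the Bloch--Kato Selmer group of their Rankin--Selberg product vanishes at every prime which is admissible in the sense of that paper.
\item Theorem \ref{thmA} also applies to unions of components of eigenvarieties, provided that their classical points have positive lower density. It does not apply to a Hida family of density zero, so we do not prove Greenberg's conjecture. Nor do we prove that almost all pairs have non-zero period.
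\end{enumerate}
\end{remark}

\section{Bilinear averages of periods}
\subsection{Notation}
We put $[G]=G(\Q)\backslash G(\A)$, which is compact, and write $R$ for right translation on $L^2([G])$. Put $G_p=G(\Q_p)$ and $G^p=G(\R)\times G(\A_f^p)$. The group $U=G(\R)K^p$ is compact and open in $G^p$. Let $\h\subset\g$ be the Lie algebras of $H_p\subset G_p$. There is a lattice $\mf k\subset\g$ with $K(m)=\exp(p^m\mf k)$ for large $m$. We put $Q_m=p^{m\dim G}$. A prime on a symbol denotes the corresponding object for $H$.

Let $B=TN$ be a Borel subgroup of $G_p$. We embed $\mf t^*$ in $\g^*$ using the root decomposition, and let $\g^*_\spl$ be the open set of $G_p$-conjugates of regular elements of $\mf t^*$. The map
\begin{equation}\label{subm}
G_p\times\mf t^*_{\mathrm{reg}}\to\g^*_\spl,\qquad(g,\lambda)\mapsto g\lambda,
\end{equation}
is a surjective submersion, so a set is null if and only if its preimage is null. Let $G_p^+$ be the image of $G^{\mathrm{sc}}(\Q_p)$. It is a closed normal subgroup of $G_p$, generated by $N$ and the opposite unipotent group. We use three facts about our groups.
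\begin{itemize}
\item[(G1)] $G$ is a rational variety, so it satisfies weak approximation. By strong approximation, the product $G^{\mathrm{sc}}(\Q)G^{\mathrm{sc}}(\Q_p)$ is dense in $G^{\mathrm{sc}}(\A)$.
\item[(G2)] There are a faithful representation $\bV$ of $G$ over $\Q$ and an $H$-fixed vector $e\in\bV$ which lies in no proper $G^{\mathrm{der}}$-stable subspace. In cases (U) and (O) take $\bV=V$; the orbit $G^{\mathrm{der}}(\R)e$ is a product of spheres. In case (T) take $\bV=\End_F(D^{\tr=0})$ and $e=\mathrm{id}$.
\item[(G3)] The Borel subgroups of $G_p$ and $H_p$ can be chosen with $\mf b\cap\mf b'=0$, and we choose them so. Indeed $B\times B'$ has an open orbit on $G$, and $\dim B+\dim B'=\dim G$ (see \cite{II,Har}). In case (T), take three distinct Borel subgroups of $\mathrm{PGL}_2$.
\end{itemize}

Fix a finite set $S$ of places of $F$ which contains the infinite places and no place above $p$. We call $w$ \emph{good} if $w\notin S$ and $w\nmid p$. We take $S$ so large that, for good $w$, the groups $K_w$ and $K'_w$ are hyperspecial and $K'_w=K_w\cap H_w$. Put $K^S=\prod_{w\text{ good}}K_w$.

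We choose Haar measures giving volume $1$ to $K_w$ for good $w$, and to $[G]$. We give $\g$ the measure which matches that of $G_p$ under $\exp$. Fix a non-trivial character $\psi$ of $\Q_p$. Put $\widehat a(\xi)=\int_\g a(Y)\psi(\xi(Y))\,dY$, and give $\g^*$ the dual measure. Finally, let $\widehat G$ be the product of the tempered dual of $G_S$ and the unramified tempered duals of the $G_w$ for good $w$. It carries the product of the Plancherel measures, which are probability measures at the good places. We make the same choices for $H$.

\subsection{Local integrals}
Let $w\nmid p$, and let $\pi_w$ and $\sigma_w$ be irreducible tempered representations of $G_w$ and $H_w$. For smooth vectors $u$ and $u'$ put
\[I(u,u')=\int_{H_w}\langle\pi_w(h)u,u\rangle\overline{\langle\sigma_w(h)u',u'\rangle}\,dh.\]
For unit spherical vectors we denote this by $I_w(\pi,\sigma)$. We recall the following results.
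\begin{itemize}
\item[(L1)] The product $\Xi_{G_w}\Xi_{H_w}$ of Harish-Chandra's functions is integrable on $H_w$, so $I(u,u')$ converges absolutely. In the unramified case, convergence persists for Satake parameters in a neighbourhood of the unitary ones. See \cite[\S4]{II}, \cite[\S2]{Har} and \cite[\S2]{Ich}.
\item[(L2)] $I$ is not identically zero if and only if $\Hom_{H_w}(\pi_w,\sigma_w)\ne0$. See \cite[Prop.~5.7]{Wal}, \cite[Thm.~14.3.1]{BP} and \cite[Thm.~6.4.1]{SV}. For compact groups this is Schur orthogonality.
\item[(L3)] For all but finitely many good $w$ we have, by \cite{II,Har,Ich},
\[I_w(\pi,\sigma)=\Delta_w\frac{L(\frac12,\pi_w\times\sigma_w^\vee)}{L(1,\pi_w,\mathrm{Ad})L(1,\sigma_w,\mathrm{Ad})},\]
where $\Delta_w=1+O(q_w^{-1})$ is a constant and $q_w$ is the size of the residue field. In particular $I_w=1+O(q_w^{-1/2})$ uniformly on the tempered spectrum.
\end{itemize}
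The Plancherel transform of a positive definite function is positive, so $I\ge0$ for almost all pairs. For good $w$, Plancherel inversion on $H_w$ and on $G_w$ gives
\begin{equation}\label{stoch}
\int I_w(\pi,\sigma)\,d\sigma_w=1,\qquad\int I_w(\pi,\sigma)\,d\pi_w=1.
\end{equation}
The spherical Plancherel measures are absolutely continuous on connected compact tori of Satake parameters, and $I_w$ is real analytic there by (L1). Hence $I_w>0$ almost everywhere, for every good $w$.

\begin{lemma}\label{unobs}
The condition at $w$ in the definition of unobstructed data holds in each of the following situations:
\begin{enumerate}
\item $K_w$ and $K'_w=K_w\cap H_w$ are hyperspecial;
\item we are in case \textup{(U)} and $w$ splits in $E$;
\item we are in case \textup{(T)}, $D_w$ is split, and one of the three levels is hyperspecial at $w$;
\item we are in case \textup{(T)}, $D_w$ is not split, and all three levels equal $H_w$.
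\end{enumerate}
\end{lemma}
\begin{proof}
We have just proved (1). Part (2) holds because tempered representations of general linear groups are generic, and generic pairs are distinguished \cite{JPSS}. Part (3) holds because a triple containing a principal series has an invariant trilinear form \cite{Pra90}. In (4) the representations are trivial.
\end{proof}

\subsection{Test functions at depth $m$}\label{ssec:test}
Let $\mc G=G^p\times\g$, where $\g$ is a group under addition. Let $\mc H$ be the convolution algebra on $\mc G$ spanned by the functions $f\otimes a$, where $a\in C_c^\infty(\g)$ and $f$ is continuous, compactly supported and $U$-finite on both sides. Every element of $\mc H$ is fixed on both sides by some self-adjoint idempotent. We write $\|\cdot\|$ for the $L^2$-norm.

The group $G(\A)$ acts on $\mc G$, by conjugation on $G^p$ and by the adjoint action on $\g$. We write $g\Phi$ for the resulting action on $\Phi\in\mc H$. For $z\in\mc G$ put $\Phi_z(z')=\Phi(z'z)$. Define
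\[j_m(g,Y)=g\exp(p^mY),\qquad R_m(\Phi)=\int_{\mc G}\Phi(z)R(j_m(z))\,dz.\]
These make sense on a given compact set once $m$ is large. All assertions involving $m$ below are for $m$ large in terms of the other data.

\begin{lemma}\label{calculus}
Let $C\subset\mc G$ be compact.
\begin{enumerate}
\item For every $x\in[G]$, the map $z\mapsto xj_m(z)$ is injective on $C$ and multiplies volumes by $Q_m^{-1}$.
\item We have $R_m(\Phi_1*\Phi_2^*)=R_m(\Phi_1)R_m(\Phi_2)^*$ and $R_m(g\Phi)=R(g)R_m(\Phi)R(g)^{-1}$. For $z\in C$ we have $R_m(\Phi_z)=R_m(\Phi)R(j_m(z))^{-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Represent $x$ in a fixed compact subset of $G(\A)$. If $\gamma xj_m(z)=xj_m(z')$ with $\gamma\in G(\Q)$, then $\gamma$ lies in a fixed finite set and is $p$-adically close to $1$. So $\gamma=1$, which proves (1). For fixed $s$ and large $m$, the Campbell--Hausdorff formula shows that $Y\mapsto\exp(p^mY)$ induces a group isomorphism $p^{-s}\mf k/p^s\mf k\cong K(m-s)/K(m+s)$. This gives (2).
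\end{proof}

For a compact open set $\Omega\subset\g^*$, let $a_\Omega$ be the function with $\widehat a_\Omega=1_\Omega$. Put
\[\Op_m(\Omega)=\int_\g a_\Omega(Y)R(\exp p^mY)\,dY.\]
If $s$ is large in terms of $\Omega$, this is the orthogonal projector onto the sum of the eigenspaces of $K(m-s)$ for the characters $\exp(p^mY)\mapsto\psi(\xi(Y))$ with $\xi\in\Omega$. Disjoint sets give orthogonal projectors.

For the rest of this section we fix a non-principal ultrafilter $\omega$ on the positive integers. We also fix, for each $m$, an arbitrary function $\alpha_m$ from the automorphic representations of $G$ to $[0,1]$. Let $P_m$ be the operator which acts by $\alpha_m(\pi)$ on $\mc A[\pi]$. It commutes with $R$, and $0\le P_m\le1$. Let $k_m^\Phi(x,y)$ be the kernel of the finite rank operator $P_mR_m(\Phi)$. By Lemma \ref{calculus}(2),
\begin{equation}\label{equiv}
k_m^{g\Phi}(x,y)=k_m^\Phi(xg,yg),\qquad k_m^\Phi(x,xj_m(z))=k_m^{\Phi_z}(x,x).
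\end{equation}

Let $\delta_x^\Phi\in L^2([G])$ represent the functional $\phi\mapsto(R_m(\Phi)\phi)(x)$. Lemma \ref{calculus}(1) gives $\|\delta_x^\Phi\|^2=Q_m\|\Phi\|^2$. Since $k_m^\Phi(x,\cdot)$ is the complex conjugate of $P_m\delta_x^\Phi$, we get
\begin{equation}\label{mass}
\int_{[G]}|k_m^\Phi(x,y)|^2dy\le Q_m\|\Phi\|^2.
\end{equation}
Also $k_m^{\Phi_1*\Phi_2^*}(x,x)=\langle P_m\delta_x^{\Phi_2},\delta_x^{\Phi_1}\rangle$. So the limit $\Theta_x(\Phi)=\lim_\omega Q_m^{-1}k_m^\Phi(x,x)$ is finite, and
\begin{equation}\label{CS}
\Theta_x(\Phi*\Phi^*)\ge0,\qquad|\Theta_x(\Phi_1*\Phi_2^*)|\le\|\Phi_1\|\|\Phi_2\|.
\end{equation}
The conjugates of $\Phi$ under $UK_p$ span a finite dimensional space. By \eqref{equiv}, the functions $x\mapsto k_m^\Phi(x,x)$ therefore lie in a finite dimensional space of continuous functions which does not depend on $m$. So the limit is uniform in $x$, and we may put
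\[\Theta(\Phi)=\int_{[G]}\Theta_x(\Phi)\,dx=\lim_\omega Q_m^{-1}\tr(P_mR_m(\Phi)).\]

\begin{lemma}\label{theta}
There is a measurable function $\theta:\widehat G\times\g^*\to[0,1]$, invariant under $G_p$ up to null sets, such that
\[\Theta(f\otimes a)=\int_{\g^*}\int_{\widehat G}\theta(\pi,\xi)\tr\pi(f)\,\widehat a(\xi)\,d\pi\,d\xi\]
whenever $f$ is bi-$K^S$-invariant. If every $\alpha_m$ is supported on $\mc F$, then $\theta=0$ almost everywhere outside $\widehat G\times\g^*_\spl$.
\end{lemma}
\begin{proof}
By \eqref{CS} there is an operator $0\le\vartheta\le1$ on the bi-$K^S$-invariant part of $L^2(\mc G)$ with $\Theta(\Phi_1*\Phi_2^*)=\langle\vartheta\Phi_1,\Phi_2\rangle$. Since $\Theta$ is a trace, $\vartheta$ commutes with left and right convolution. By the Plancherel theorem \cite[\S18.8]{Dix} it is multiplication by a function $\theta$. Invariance follows from $\Theta(g\Phi)=\Theta(\Phi)$.

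The closed set $K_p\mf n^\perp\subset\g^*$ differs from $\g^*_\spl$ by a null set. Let $\Omega$ be compact, open, $K_p$-stable and disjoint from $\mf n^\perp$. It suffices to show that, for large $m$, the projector $\Op_m(\Omega)$ kills every principal series. Choose $s$ so large that $\psi\circ\xi$ is non-trivial on $\mf n\cap p^{-s}\mf k$ for every $\xi\in\Omega$. In a representation induced from $B$, evaluation at $1$ is $N$-invariant, so it kills the image of $\Op_m(\Omega)$. This image is $K_p$-stable and $G_p=BK_p$. Hence the image is zero.
\end{proof}

We also fix arbitrary functions $\beta_m$ from the automorphic representations of $H$ to $[0,1]$. They give $P'_m$, $\Theta'$, $\vartheta'$ and $\theta'$ in the same way.

\subsection{Mautner's lemma}
The following consequence of \cite{Mau} is the reason for working with $\g^*_\spl$.

\begin{lemma}\label{mautner}
Let $\Delta\subset G_p$ be a discrete subgroup with a finite dimensional unitary representation $\mc E$. Let $r:\g^*_\spl\to\mc E$ be measurable and $\Delta$-equivariant almost everywhere. Suppose that $\int_{\Delta\backslash G_p}\|r(g\xi)\|^2dg<\infty$ for almost all $\xi$. Then for each $g_1\in G_p^+$ we have $r(g_1\xi)=r(\xi)$ almost everywhere.
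\end{lemma}
\begin{proof}
As $\Delta$ is countable, we may assume that $r$ is Borel and equivariant everywhere. For almost every $\lambda\in\mf t^*_{\mathrm{reg}}$, the function $\phi(g)=r(g\lambda)$ is a vector in the unitary representation of $G_p$ induced from $\mc E$. It is fixed by $T$. Choose $t\in T$ such that $t^int^{-i}\to1$ for all $n\in N$. Then
\[\|n\phi-\phi\|=\|t^int^{-i}\phi-\phi\|\to0,\]
so $N$ fixes $\phi$. The same holds for the opposite group, hence for $G_p^+$. Since $G_p^+$ is normal, $\phi$ is also left invariant under $G_p^+$ almost everywhere. Now use \eqref{subm}.
\end{proof}

For $x\in G(\A)$, let $\Gamma_x$ be the projection to $G_p$ of $x^{-1}G(\Q)x\cap UG_p$. It is a cocompact lattice. For $\gamma\in\Gamma_x$ let $u(\gamma)\in U$ be the other component. Then $xu(\gamma)\gamma=x$ in $[G]$.

\subsection{The kernel near the Hecke correspondences}
Let $\mc H_\spl\subset\mc H$ be the span of the $f\otimes a_\Omega$ with $\Omega\subset\g^*_\spl$. It is stable under $\Phi\mapsto\Phi_z$ and $\Phi\mapsto g\Phi$.

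\begin{proposition}\label{QE}
If $\Phi\in\mc H_\spl$, then $\Theta_x(\Phi)=\Theta(\Phi)$ for every $x\in[G]$.
\end{proposition}
\begin{proof}
Fix $x$, and a finite dimensional space $\mc E$ of test functions on $G^p$ which is stable under conjugation by $U$. The map
\[\Omega\mapsto\big(f\mapsto\Theta_x(f\otimes a_\Omega)\big)\in\mc E^*\]
is additive. Its norm is $O(\vol\Omega)$ by \eqref{CS}, because $a_\Omega$ is a self-adjoint idempotent with $\|a_\Omega\|^2=\vol\Omega$. So it has a bounded density $r:\g^*\to\mc E^*$. By \eqref{equiv}, $r(\gamma\xi)=u(\gamma)r(\xi)$ for $\gamma\in\Gamma_x$. Lemma \ref{mautner} now gives, for $g\in G_p^+$ and $\Omega\subset\g^*_\spl$,
\[\Theta_{xg}(f\otimes a_\Omega)=\Theta_x(f\otimes a_{g\Omega})=\Theta_x(f\otimes a_\Omega).\]
By strong approximation, the continuous function $x\mapsto\Theta_x(\Phi)$ is invariant under the image of $G^{\mathrm{sc}}(\A)$. It therefore factors through a compact abelian group. We must show that its integral against each non-trivial character $\chi$ of that group is zero.

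By weak approximation, $\chi$ is non-trivial on $G_w$ for infinitely many $w$. Choose such a good place $w$ at which $\chi$ is unramified and $\Phi$ has the factor $1_{K_w}$. For $\varphi$ in the spherical Hecke algebra at $w$, put
\[\ell(\varphi)=\int_{[G]}\Theta_x(\Phi*\varphi)\chi(x)\,dx=\lim_\omega Q_m^{-1}\tr\big(\chi P_mR_m(\Phi)R(\varphi)\big).\]
By \eqref{CS}, $\ell$ is continuous for the $L^2$-norm. Let $\varphi_0=1_{K_wgK_w}$, where $\chi(g)\ne1$. We have $R(\varphi_0)\chi=\chi(g)\chi R(\varphi_0)$, and $R(\varphi_0)$ commutes with the other operators in the trace. Cyclicity of the trace gives $\ell(\varphi*\varphi_0)=0$ for all $\varphi$. The Satake transform of $\varphi_0$ is non-zero almost everywhere, so the functions $\varphi*\varphi_0$ are $L^2$-dense in the spherical Hecke algebra. Thus $\ell(1_{K_w})=0$, as required.
\end{proof}

\subsection{The rest of the kernel}
We regard $[H]$ as a subset of $[G]$. Integrals over subsets of $[H]$ are taken with its own probability measure.

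\begin{proposition}\label{tail}
Let $\Phi=f\otimes a_{\Omega_0}$ with $\Omega_0\subset\g^*_\spl$, and let $x\in H(\A)$. Then $Q'_mQ_m^{-2}\int_{[H]}|k_m^\Phi(x,y)|^2dy$ is bounded in $m$. Moreover
\[\lim_C\lim_\omega\frac{Q'_m}{Q_m^2}\int_{[H]\smallsetminus xj_m(C)}|k_m^\Phi(x,y)|^2dy=0,\]
where $C$ runs through an increasing sequence of compact open sets exhausting $\mc G'=H^p\times\h$.
\end{proposition}
\begin{proof}
Translating by $x_p^{-1}$ and using \eqref{equiv}, we may assume that $x_p=1$. Then $\Gamma=\Gamma_x$ is contained in $G(\Q)$, so it acts on $\bV$.

\emph{Step 1: a limit measure.} Let $f_1,\dots,f_d$ be an orthonormal basis of a space of test functions which contains $f$ and is stable under conjugation by $U$. For $\Omega$ compact open and $Y\subset[G]$ Borel, put
\[\mu_{m,\Omega}(Y)=Q_m^{-1}\sum_i\int_Y|k_m^{f_i\otimes a_\Omega}(x,y)|^2dy,\]
using the measure of $[G]$. This does not depend on the basis.

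Let $\bX$ be the ultrapower of $[G]$ along $\omega$. The formula $\mu_\Omega(\prod_\omega Y_m)=\lim_\omega\mu_{m,\Omega}(Y_m)$ extends to a countably additive measure on the $\sigma$-algebra generated by such ultraproducts \cite{Loeb}. By \eqref{mass} and \eqref{equiv},
\begin{equation}\label{mu}
\mu_\Omega(\bX)\le d\vol\Omega,\qquad\mu_{\gamma\Omega}(\mathbf Y)=\mu_\Omega(\mathbf Yu(\gamma)\gamma)\quad(\gamma\in\Gamma).
\end{equation}

\emph{Step 2: a countable partition.} Fix a $p$-adic norm on $\bV\otimes\Q_p$. Represent $\by\in\bX$ by a sequence $(y_m)$ in a compact subset of $G(\A)$. Let $A(\by)$ be the set of $a\in\bV$ for which there is a \emph{rational} vector $b\in\bV$ with
\[\lim_\omega p^m\|y_{m,p}a-b\|<\infty.\]
This is a $\Q$-subspace of $\bV$. Two such representatives of $\by$ differ by elements of a finite subset of $G(\Q)$, hence by a single element along $\omega$. So $A(\by)$ is well defined, and $A(\by u(\gamma)\gamma)=\gamma^{-1}A(\by)$. Put $\bX_A=\{\by:A(\by)\supset A\}$.

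We can describe $\bX_A$ at finite level. Fix a compact open set $\mc C\subset G(\A)$ which is right $UK_p$-invariant and maps onto $[G]$, and enumerate $\Hom_\Q(A,\bV)$. Let $X_A(m,s)$ be the image of the set of $y\in\mc C$ such that $y_p|_A$ is within $p^{s-m}$ of one of the first $s$ maps. Then $\bX_A$ is the increasing union over $s$ of the sets $\prod_\omega X_A(m,s)$. In particular it is measurable.

For fixed $s_0$ and large $s$, the set $X_A(m,s)$ is right invariant under $UK(m-s_0)$. Hence, for large $s$, multiplication by its characteristic function commutes with $\Op_m(\Omega)$. The complex conjugate of $k_m^{f_i\otimes a_\Omega}(x,\cdot)$ lies in the image of $\Op_m(\Omega)$. By orthogonality, for disjoint $\Omega_1$ and $\Omega_2$ the measures $\mu_{\Omega_1\cup\Omega_2}$ and $\mu_{\Omega_1}+\mu_{\Omega_2}$ agree on each $\bX_A$. We have $\bX_0=\bX$ and $\bX_A\cap\bX_{A'}=\bX_{A+A'}$. So the two measures agree on the $\sigma$-algebra generated by these countably many sets.

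Consequently $\Omega\mapsto\mu_\Omega\{\by:A(\by)=A\}$ has a density $r_A\ge0$ on $\g^*$. By \eqref{mu}, almost everywhere we have
\[\sum_Ar_A(\xi)\le d,\qquad r_{\gamma A}(\gamma\xi)=r_A(\xi)\quad(\gamma\in\Gamma).\]

\emph{Step 3: if $e\in A\ne\bV$, then $r_A=0$ almost everywhere on $\g^*_\spl$.} Let $\Delta$ be the stabiliser of $A$ in $\Gamma$. Then $r_A$ is $\Delta$-invariant, and
\begin{equation}\label{summable}
\sum_{\gamma\in\Delta\backslash\Gamma}r_A(\gamma\xi)=\sum_{\gamma\in\Delta\backslash\Gamma}r_{\gamma^{-1}A}(\xi)\le d.
\end{equation}
Hence $\int_{\Delta\backslash G_p}r_A(g\xi)\,dg\le d\vol(\Gamma\backslash G_p)$ for almost all $\xi$. By Lemma \ref{mautner}, applied to $r_A^{1/2}$, the restriction of $r_A$ to $\g^*_\spl$ is invariant under $\Gamma^+=\Gamma\cap G_p^+$. By strong approximation, the Zariski closure of $\Gamma^+$ contains the connected group $G^{\mathrm{der}}$. By (G2), that group does not preserve $A$. So the orbit $\Gamma^+A$ is infinite. Infinitely many terms in \eqref{summable} are then equal to $r_A(\xi)$, which must be zero. We conclude that
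\begin{equation}\label{null}
\mu_{\Omega_0}\{\by:e\in A(\by)\ne\bV\}=0.
\end{equation}

\emph{Step 4: restriction to $[H]$.} Choose $s_1\geq0$ such that $a_{\Omega_0}$ is invariant under $p^{s_1}\mf k$, and put $U_m=UK(m+s_1)$. The function $k_m^\Phi(x,\cdot)$ is $K(m+s_1)$-invariant and involves a fixed finite set of $U$-types. So $|k_m^\Phi(x,y)|^2$ is at most a constant times its average over $yU_m$.

Each $U_m$-orbit in $[G]$ has volume $\asymp Q_m^{-1}$, by Lemma \ref{calculus}(1). It meets $[H]$ in a set of measure $O(1/Q'_m)$. Indeed, if $y,y'$ lie in a fixed compact subset of $H(\A)$ and $y'\in\gamma yU_m$ with $\gamma\in G(\Q)$, then $\gamma$ lies in a fixed finite set; and $\gamma yU_m\cap H(\A)$ is empty or a coset of $U_m\cap H(\A)$. It follows that for every Borel set $Y\subset[H]$,
\begin{equation}\label{restrict}
\frac{Q'_m}{Q_m^2}\int_Y|k_m^\Phi(x,y)|^2dy\ll\mu_{m,\Omega_0}(YU_m),
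\end{equation}
uniformly in $m$ and $Y$. Taking $Y=[H]$ proves the first assertion.

We claim that for each $s$ there is a $C$ such that $[H]\cap X_{\bV}(m,s)\subset xj_m(C)$ for large $m$. Represent a point of the left side by $y$ in a fixed compact subset of $H(\A)$. Then $y_p$ is within $O(p^{-m})$ of an element $\delta$ of a fixed finite subset of $\End_\Q(\bV)$. For large $m$, compactness forces $\delta\in H_p$. As $\bV$ is faithful, $\delta\in H(\Q)$. So $x^{-1}\delta^{-1}y\in H(\A)$ is bounded away from $p$ and is within $O(p^{-m})$ of $1$ at $p$. This proves the claim.

Now put $\mathbf Y_C=\prod_\omega([H]\smallsetminus xj_m(C))U_m$. These sets decrease with $C$. Each of their points satisfies $e\in A(\by)$, because $H$ fixes $e$. By the claim, and the $U_m$-invariance of $X_{\bV}(m,s)$ for large $s$, their intersection does not meet $\bX_{\bV}$. By \eqref{null} the intersection is null, so $\mu_{\Omega_0}(\mathbf Y_C)\to0$. We conclude using \eqref{restrict}.
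\end{proof}

\subsection{The limit formula}
Let $f_S$ be a self-adjoint idempotent test function on $G_S$, and let $\Omega\subset\g^*_\spl$ be compact and open. Put $f=f_S\otimes1_{K^S}$ and $\Phi=f\otimes a_\Omega$, so that $R_m(\Phi)$ is an orthogonal projector. For automorphic $\pi$ and $\sigma$ define
\[\mc P_m(\pi,\sigma)=\sum_{\phi,\phi'}\Big|\int_{[H]}\phi(h)\overline{\phi'(h)}\,dh\Big|^2,\]
where $\phi$ and $\phi'$ run over orthonormal bases of $R_m(\Phi)\mc A[\pi]$ and $\mc A'[\sigma]$. The local analogue is $I_S(\pi,\sigma)=\sum_{u,u'}I(u,u')$. Here $I$ is the integral over $H_S$, $u$ runs over an orthonormal basis of the image of $\pi_S(f_S)$, and $u'$ runs over an orthonormal basis of $\sigma_S$ adapted to its $U'$-types. Only finitely many terms are non-zero.

\begin{theorem}\label{formula}
As $\Sigma$ runs through finite sets exhausting the good places, we have
\begin{multline*}
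\lim_\omega\frac1{Q_m}\sum_{\pi,\sigma}\alpha_m(\pi)\beta_m(\sigma)\mc P_m(\pi,\sigma)\\
=\lim_\Sigma\int_\Omega\int_{\widehat G}\int_{\widehat H}\theta(\pi,\xi)\,\theta'(\sigma,\xi|_\h)\,I_S(\pi,\sigma)\prod_{w\in\Sigma}I_w(\pi,\sigma)\,d\sigma\,d\pi\,d\xi.
\end{multline*}
\end{theorem}
\begin{proof}
Let $M_m$ be the operator on $L^2([H])$ with kernel $Q'_mQ_m^{-1}k_m^\Phi(x,y)$. The left side of the formula is $\lim_\omega\tr(P'_mM_m)/Q'_m$. Define $\rho(z)=\Theta(\Phi_z)$ for $z\in\mc G'$. By \eqref{equiv} and Proposition \ref{QE},
\[\lim_\omega Q_m^{-1}k_m^\Phi(x,xj_m(z))=\rho(z).\]
The limit is uniform for $z$ in a compact set, since the corresponding $\Phi_z$ span a finite dimensional space. The first assertion of Proposition \ref{tail}, with Lemma \ref{calculus}(1) for $H$, shows that $\rho\in L^2(\mc G')$.

Let $\Phi'\in\mc H'$. The kernel of $R'_m(\Phi')$ equals $Q'_m\Phi'(z)$ at $(x,xj_m(z))$, and vanishes at all other points. We claim that the Hilbert--Schmidt norms satisfy
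\begin{equation}\label{HS}
\lim_\omega\frac1{Q'_m}\|M_m-R'_m(\Phi')\|_{\mathrm{HS}}^2=\|\rho-\Phi'\|^2.
\end{equation}
First fix $x$, and integrate the squared absolute value of the kernel over $y$. If $C$ contains the support of $\Phi'$, then the set $xj_m(C)$ contributes $\int_C|\rho-\Phi'|^2$ to the limit. By Proposition \ref{tail}, the contribution of its complement tends to $0$ with $C$. So the limit is $\|\rho-\Phi'\|^2$ for each $x$. As in \S\ref{ssec:test}, these functions of $x$ lie in a fixed finite dimensional space, because the $U'K'_p$-conjugates of $(\Phi,\Phi')$ do. We may therefore integrate over $x$, which proves \eqref{HS}.

The functions in the image of $R_m(\Phi)$ are invariant under $K^SK(m+s_1)$ for a fixed $s_1$, and involve a fixed finite set of $U$-types. So there is a self-adjoint idempotent $\Psi\in\mc H'$, with factor $1_{K'^S}$, such that $R'_m(\Psi)M_m=M_m$ for all large $m$. Enlarging it, we may also assume that $\Psi*\rho=\rho$. If $\Phi'=\Psi*\Phi'$ is bi-$K'^S$-invariant, then \eqref{HS} and the Cauchy--Schwarz inequality give
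\[\Big|\lim_\omega\tr(P'_mM_m)/Q'_m-\Theta'(\Phi')\Big|\le\|\Psi\|\|\rho-\Phi'\|.\]
Here $\Theta'(\Phi')=\langle\vartheta'\Phi',\Psi\rangle$. Letting $\Phi'$ tend to $\rho$, we find that the left side of the formula equals $\langle\vartheta'\rho,\Psi\rangle$.

It remains to compute this inner product. By Lemma \ref{theta} and the trace property,
\[\rho(h,Y)=\int_\Omega\int_{\widehat G}\theta(\pi,\xi)\tr\big(\pi(f)\pi(h)^{-1}\big)\psi(-\xi(Y))\,d\pi\,d\xi.\]
Let $\rho_\Sigma$ agree with $\rho$ where $h_w\in K'_w$ for all good $w\notin\Sigma$, and vanish elsewhere. Then $\rho_\Sigma\to\rho$ in $L^2$, and $\Psi*\rho_\Sigma=\rho_\Sigma$.

We compute the Plancherel transform of $\rho_\Sigma$. In the variable $Y$ it is given by pushing forward the measure in $\xi$ under $\xi\mapsto\xi|_\h$. In the variable $h$ the integrand is dominated by a multiple of $\prod_{w\in S\cup\Sigma}\Xi_{G_w}$. By (L1), the transform is thus given by absolutely convergent integrals against the matrix coefficients of $\sigma$. These integrals are $I_S\prod_{w\in\Sigma}I_w$. Hence $\langle\vartheta'\rho_\Sigma,\Psi\rangle$ is the triple integral in the statement.
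\end{proof}

\section{Non-vanishing of periods}
We know nothing about $\theta$ and $\theta'$ beyond Lemma \ref{theta}. So we must show that the right side of Theorem \ref{formula} can be made positive for any non-zero functions of this kind.

\subsection{Positivity}
The first lemma deals with the prime $p$.

\begin{lemma}\label{atp}
Let $\mc O\subset\g^*_\spl$ and $\mc O'\subset\h^*_\spl$ have positive measure, and be invariant up to null sets under $G_p$ and $H_p$. Then $\{\xi\in\mc O:\xi|_\h\in\mc O'\}$ has positive measure.
\end{lemma}
\begin{proof}
By \eqref{subm} we may assume that $\mc O=G_p\Lambda$ and $\mc O'=H_p\Lambda'$, where $\Lambda\subset\mf t^*_{\mathrm{reg}}$ and $\Lambda'\subset\mf t'^*_{\mathrm{reg}}$ have positive measure. By (G3) there is a linear map $s:\mf t^*\times\mf t'^*\to\g^*$ such that $s(\lambda,\lambda')$ agrees with $\lambda$ on $\mf b$ and with $\lambda'$ on $\mf b'$. For regular $\lambda$ we have $\lambda+\mf b^\perp=N\lambda$. So, for regular $\lambda$ and $\lambda'$, the form $s(\lambda,\lambda')$ is conjugate to $\lambda$ and its restriction to $\h$ is conjugate to $\lambda'$.

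Choose $(\lambda_0,\lambda_0')\in\Lambda\times\Lambda'$ all of whose neighbourhoods meet $\Lambda\times\Lambda'$ in positive measure. Near $\xi_0=s(\lambda_0,\lambda'_0)$ there is an analytic map $c$ sending $\xi$ to the pair close to $(\lambda_0,\lambda'_0)$ which is conjugate to $(\xi,\xi|_\h)$. Since $c\circ s$ is the identity, $c$ is a submersion at $\xi_0$. Hence $c^{-1}(\Lambda\times\Lambda')$ has positive measure.
\end{proof}

The second lemma deals with the good places, where the Euler product does not converge. It uses the behaviour of maximal correlation under products, as in Witsenhausen \cite{Wit}.

\begin{lemma}\label{product}
For $i\ge1$ let $X_i$ and $X'_i$ be probability spaces. Let $I_i$ be a measurable function on $X_i\times X'_i$ which is positive almost everywhere and has integral $1$ in each variable. Suppose that $|I_i-1|\le\frac12$ for all large $i$. Let $\eta$ and $\eta'$ be non-negative measurable functions on $\prod X_i$ and $\prod X'_i$, neither of which is zero almost everywhere. Then
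\[\liminf_{k\to\infty}\iint\eta(x)\eta'(x')\prod_{i\le k}I_i(x_i,x'_i)\,dx\,dx'>0.\]
\end{lemma}
\begin{proof}
We may assume that $\eta$ and $\eta'$ are the characteristic functions of sets $Y$ and $Y'$. By martingale convergence, for large $k_0$ there is a set $Y_0\subset\prod_{i\le k_0}X_i$ of positive measure over which all fibres of $Y$ have measure at least $\frac34$. Choose $Y'_0$ similarly. We take $k_0$ so large that $|I_i-1|\le\frac12$ for $i>k_0$.

For $i>k_0$, the operator with kernel $I_i$ sends $1$ to $1$. It preserves the functions of mean zero and has norm at most $\frac12$ on them. The operator with kernel $\prod_{k_0<i\le k}I_i$, on the products over all $i>k_0$, has the same properties, since it is a tensor product of such operators with an averaging operator. Its matrix coefficient on the characteristic functions of two sets of measure at least $\frac34$ is therefore at least $\frac9{16}-\frac12\cdot\frac3{16}>\frac14$. So for $k\ge k_0$ our integral is at least $\frac14\int_{Y_0\times Y'_0}\prod_{i\le k_0}I_i$, which is positive.
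\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Suppose that there are counterexamples $(\mc S_m,\mc S'_m)$ for infinitely many $m$. Choose $\omega$ to contain this set of integers. Let $\alpha_m$ and $\beta_m$ be the characteristic functions of $\mc S_m$ and $\mc S'_m$, and let them be zero for the other $m$. The left side of Theorem \ref{formula} is then zero for every choice of $f_S$ and $\Omega$.

Let $\Phi_0\in\mc H$ be the product of the idempotents attached to $\mc L$, $K^p$ and $\mf k$. Then $\Theta(\Phi_0)=\lim_\omega d_m(\mc S_m)\ge\varepsilon$. For a tempered $\pi_S$, let $\mc O(\pi_S)$ be the set of $\xi\in\g^*_\spl$ such that $\theta(\pi_S,\cdot,\xi)$ is not zero almost everywhere, as a function of the components at the good places. By Lemma \ref{theta}, there is a set of $\pi_S$ of positive measure, of weight $\mc L$ and with fixed vectors for the given level, for which $\mc O(\pi_S)$ has positive measure and is invariant up to null sets. The same holds for $H$, with sets $\mc O'(\sigma_S)$.

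By Lemma \ref{atp} and Fubini's theorem, the set of such triples $(\pi_S,\sigma_S,\xi)$ with $\xi\in\mc O(\pi_S)$ and $\xi|_\h\in\mc O'(\sigma_S)$ has positive measure. Let $f_S$ run through the idempotents attached to $\mc L$ and to a sequence of compact open subgroups shrinking to $1$. The data are unobstructed, so by (L2) almost every one of these triples has $I_S(\pi,\sigma)>0$ for some $f_S$ in the sequence. By countability we can fix $f_S$ and $\Omega$ such that the triples with $I_S>0$ and $\xi\in\Omega$ still have positive measure.

For each of these triples, Lemma \ref{product} applies to the integral over the good places. Its hypotheses hold by \eqref{stoch}, the positivity of $I_w$, and (L3). By Fatou's lemma the right side of Theorem \ref{formula} is positive. This is a contradiction.
\end{proof}

\section{The big Hecke algebra}
\subsection{Notation and preliminaries}\label{ssec:hecke}
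In this subsection only, $G$ denotes either of the two unitary groups in case (U), or one of the three copies of $D^\times/F^\times$ in case (T). Thus $G_p$ is a product of groups $\GL_k(F_v)$ or $\mathrm{PGL}_2(F_v)$.

Let $\mc O$ now be the ring of integers of a finite extension of $\Q_p$ in $\Qpbar$, with uniformiser $\varpi$. Put $X=G(\Q)\backslash G(\A_f)/K^p$, and let $\Pi=C(X,\mc O)$ be the module of continuous functions. The big Hecke algebra $\T$ is the inverse limit over $m$ of the $\mc O$-subalgebras of $\End C(X/K(m),\mc O/\varpi^m)$ generated by the spherical Hecke operators at the good places where the group is split. It acts faithfully on $\Pi$, by continuous operators commuting with $G_p$. It is Noetherian, because it is a finite product of quotients of deformation rings of Galois determinants \cite{CH,Che}.

Through $\Qpbar\cong\C$, the weight $\mc L$ gives an algebraic representation $\mc L_p$ of $G_p$. There is an isomorphism
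\begin{equation}\label{dict}
\mc A_{\mc L}:=\Hom_{G(\R)}\Big(\mc L,\bigoplus_\pi\mc A[\pi]^{K^p}\Big)\cong\varinjlim_m\Hom_{K(m)}(\mc L_p,\Pi\otimes\Qpbar),
\end{equation}
compatible with $G_p$ and the Hecke operators \cite[\S3.2]{Eme}. Explicitly, a locally constant $G(\Q)$-equivariant map $\phi:G(\A_f)\to\mc L^\vee$ and a vector $u\in\mc L$ give the complex function $\langle\phi(g_f),g_\infty u\rangle$ and the $p$-adic function $\langle\phi(g_f),g_pu\rangle$. This description is compatible with restriction to subgroups. Each $t\in\T$ acts on the $\pi$-part of $\mc A_{\mc L}$ by a scalar $t(\pi)$, and this defines the point of $\Spec\T$ attached to $\pi$.

The next lemma is a standard d\'evissage for pro-$p$ groups.

\begin{lemma}\label{rank}
Let $t\in\T$ be non-zero. There is an integer $m_1\geq1$ such that, for every continuous finite dimensional $\Qpbar$-representation $\tau$ of $K(m_1)$, the rank of $t$ on $\Hom_{K(m_1)}(\tau,\Pi\otimes\Qpbar)$ is at least $\dim\tau$.
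\end{lemma}
\begin{proof}
Divide the endomorphism $t$ by a power of $\varpi$ so that it preserves $\Pi$ and is non-zero on $\Pi/\varpi$. Choose $m_1$ such that $K(m_1)$ acts freely on $X$ and $t$ is non-zero on $(\Pi/\varpi)^{K(m_1)}$. After enlarging $\mc O$, choose a stable lattice in $\tau^\vee$. By freeness, the functor $M\mapsto(\Pi\otimes M)^{K(m_1)}$ is exact and commutes with reduction modulo $\varpi$. Since $K(m_1)$ is pro-$p$, the reduction of our lattice is a successive extension of $\dim\tau$ trivial characters. So the reduction of $t$ preserves a filtration with $\dim\tau$ graded pieces, and is non-zero on each of them. Its rank is therefore at least $\dim\tau$, and the rank in characteristic $0$ is no smaller.
\end{proof}

We recall the types for principal series of $\GL_k(F_v)$ \cite{How,Roc,BK}. Let $\chi=(\chi_i)$ be a tuple of pairwise distinct characters of $\mc O_{F_v}^\times$, and let $c_{ij}$ be the exponent of the conductor of $\chi_i/\chi_j$. Let $J_\chi$ be the group of matrices with unit diagonal entries, whose $(i,j)$ entry has valuation at least $\lfloor c_{ij}/2\rfloor$ for $i<j$ and at least $\lceil c_{ij}/2\rceil$ for $i>j$. Then $\chi$ extends to a character $\rho_\chi$ of $J_\chi$ which is trivial on the upper and lower unipotent parts. An irreducible representation containing $\rho_\chi$ is an irreducible principal series, induced from an extension of $\chi$, and contains $\rho_\chi$ exactly once. We use the same notation for products over $v\mid p$. For $\mathrm{PGL}_2$ we require $\chi_1\chi_2=1$.

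\begin{proposition}\label{density}
If $t\in\T$ is non-zero, then $\liminf_md_m\{\pi\in\mc F:t(\pi)\ne0\}>0$.
\end{proposition}
\begin{proof}
Let $T_0$ be the diagonal torus of $K_p$, and let $m_1$ be as in Lemma \ref{rank}. Let $\mc X_m$ be the set of characters of $T_0/(T_0\cap K(m))$ all of whose ratios $\chi_{v,i}/\chi_{v,j}$, for $i\neq j$, are non-trivial on $1+p^{m-c}\mc O_{F_v}$. We fix $c$ so that, for large $m$, this set contains at least half of all the characters. Thus $|\mc X_m|\gg p^{m\dim T}$.

For $\chi\in\mc X_m$ put $J^1_\chi=J_\chi\cap K(m_1)$. Its index in $K(m_1)$ is $\gg p^{m\dim N}$. Apply Lemma \ref{rank} to the tensor product of $\mc L_p$ with the representation induced from $\rho_\chi|_{J^1_\chi}$. By \eqref{dict} and Frobenius reciprocity, the $\rho_\chi$-eigenspace of $J^1_\chi$ in $t\mc A_{\mc L}$ has dimension $\gg p^{m\dim N}$.

For large $m$ we have $J_\chi/J^1_\chi=T_0/(T_0\cap K(m_1))$. So this eigenspace is the sum of the $\rho_{\chi\nu}$-eigenspaces of $J_\chi=J_{\chi\nu}$, where $\nu$ runs over the characters of this fixed finite group. Each $\chi\nu$ lies in $\mc X_m$. Hence
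\[\sum_{\chi\in\mc X_m}\dim\Hom_{J_\chi}(\rho_\chi,t\mc A_{\mc L})\gg p^{m(\dim T+\dim N)}.\]

An irreducible $G_p$-summand of $t\mc A_{\mc L}$ contributes at most the order of the Weyl group to this sum. If it contributes at all, then it is an irreducible principal series whose $K(m)$-invariants have dimension $|B\backslash G_p/K(m)|\gg p^{m\dim N}$. Now $t\mc A_{\mc L}$ is the sum of the $\pi$-parts with $t(\pi)\ne0$, and $\dim G=\dim T+2\dim N$. The result follows.
\end{proof}

\subsection{Classical points with non-zero central value}
We return to the pair $H\subset G$, in case (U) or (T). We may choose $K'_p\subset K_p$. We use the following known implication.
\begin{itemize}
\item[($*$)] Suppose that each of $\pi$ and $\sigma$ is generic at some finite place where its group is split. If $(\pi,\sigma)$ has non-zero period, then its central $L$-value is non-zero.
\end{itemize}
In case (T) the hypothesis excludes one-dimensional representations, and ($*$) follows from Ichino's formula \cite{Ich}. In case (U) the hypothesis forces the Arthur parameters \cite{Mok,KMSW} to be generic, and ($*$) is one direction of the Gan--Gross--Prasad conjecture, proved in \cite{BLZZ,BCZ}.

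\begin{proof}[Proof of Theorem \ref{thmB}]
An irreducible component of a Noetherian scheme contains a non-empty open subset of the scheme. So it suffices to treat open subsets defined by $t\ne0$ and $t'\ne0$, for non-zero elements $t$ and $t'$ of the Hecke algebras. In case (T) we have three such elements, and we put $t=t_1\otimes t_2$ and $t'=t_3$.

By Proposition \ref{density}, the sets $\{\pi\in\mc F:t(\pi)\ne0\}$ and $\{\sigma\in\mc F':t'(\sigma)\ne0\}$ have positive lower density. (In case (T) we apply the proposition to each factor.) By Theorem \ref{thmA} they contain a pair $(\pi,\sigma)$ with non-zero period. Irreducible principal series are generic, so ($*$) proves the first two parts.

For the third part, choose a good split place $w$ at which $\pi$ and $\sigma$ are generic. Multiply $t$ and $t'$ by the Hecke operators at $w$ with Satake transform $\prod_{i\ne j}(x_i/x_j-q_w)$, on each factor in case (T). We still have $t(\pi)t'(\sigma)\ne0$, and now every representation at which $t$ or $t'$ is non-zero is generic at $w$.

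For $g\in G(\A_f^p)$, define a continuous map $\mathrm{res}_g:\Pi[1/p]\to\Pi'[1/p]$ by translating by $g$, restricting to $H$, and averaging over $K'^p$. The projection to $\mc A'[\sigma]$ of the restriction of $\mc A[\pi]$ is a non-zero subrepresentation, so it has non-zero $K'^p$-invariants. Also $\mc A[\pi]$ is spanned by the $G(\A_f^p)$-translates of its $K^p$-invariants. Hence $t'\circ\mathrm{res}_g\circ t\ne0$ for some $g$.

The space $X$ is a finite union of quotients of $K_p$ by finite groups, and algebraic functions are dense in the continuous functions on $K_p$. So the forms of level $K^pK_p$, of all weights, span a dense subspace of $\Pi[1/p]$. It follows that $t'\circ\mathrm{res}_g\circ t$ is non-zero on $\mc A[\pi^\circ]^{K^pK_p}$ for some $\pi^\circ$. Its values on this space are forms of level $K'^pK'_p$. Choose $\sigma^\circ$ such that one of these values has a non-zero $\sigma^\circ$-component. Then $\pi^\circ$ and $\sigma^\circ$ are unramified at $p$, we have $t(\pi^\circ)t'(\sigma^\circ)\ne0$, and the pair has non-zero period. We conclude by ($*$).
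\end{proof}

\begin{corollary}
Suppose that we are in case \textup{(U)} and that the data are unobstructed. Let $\mc B$ be the set of $\pi\in\mc F$ for which some irreducible component of $\Spec\T'$ contains no $\sigma\in\mc F'$ with $L(\frac12,\mathrm{BC}(\pi)\times\mathrm{BC}(\sigma^\vee))\ne0$. Then $d_m(\mc B)\to0$. The same holds with the roles of $G$ and $H$ exchanged.
\end{corollary}
\begin{proof}
There are finitely many components, so we may consider one at a time. Its points in $\mc F'$ have positive lower density by Proposition \ref{density}. If the corresponding part of $\mc B$ did not have density tending to $0$, we would contradict Theorem \ref{thmA} and ($*$).
\end{proof}

\begin{remark}
Theorem \ref{thmB} shows that the pairs with non-zero central value are not contained in $(Y\times Z')\cup(Z\times Y')$ for any proper closed subsets $Y\subset Z$ and $Y'\subset Z'$. In particular both of their projections are Zariski dense. We have not shown that the pairs themselves are dense in the product. The coefficients in Theorem \ref{formula} must have the form $\alpha(\pi)\beta(\sigma)$, and so they cannot detect a general closed subset.
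\end{remark}

\end{document}
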